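\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
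\newcommand{\sE}{\mathscr{E}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\tpi}{\tilde\pi}

\title{Shalika families of arbitrary slope for GL(2n):\\ dimension, ramification and $p$-adic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a cohomological cuspidal representation of $\GL_{2n}/\Q$ with a Shalika model, of regular weight, spherical and regular at $p$, and with irreducible Galois representation. We determine the dimension of the Shalika families through each of its $(2n)!$ $p$-refinements, with no hypothesis on the slope. For such $\pi$ this proves the dimension formula conjectured by Barrera Salazar, Graham and Williams. At a spin refinement we show that the family is \'etale over the pure weight space if and only if the Frobenius and Hodge flags are in general position. In tame level 1 we construct an $(n+2)$-variable $p$-adic $L$-function on this family, which recovers the twisted critical $L$-values of $\pi$ even when the weight map ramifies.

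The main tool is a family of overconvergent classes in top degree, pushed forward from an ordinary Eisenstein family on $\GL_{2n-1}$. It takes the place of the control theorem.
\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Motivation}

A regular cuspidal eigenform of small slope lies on a Coleman family that is \'etale over weight space, and its $p$-adic $L$-function varies along that family. At critical slope the weight map can ramify. Bella\"iche \cite{Bel12} showed that in this case the $p$-adic $L$-function vanishes throughout the range of interpolation, and that the complex $L$-values reappear in one of its derivatives along the eigencurve.

For symplectic representations of $\GL_{2n}$, the small slope half of this picture is due to Barrera Salazar, Dimitrov, Graham, Jorza and Williams \cite{BDGJW}. In higher rank the slope hypothesis is a severe one. If $\pi$ is ordinary at $p$, for instance, only one of its $(2n)!$ refinements satisfies it. This paper treats all of the refinements. Under the hypotheses (H1--3) of \S\ref{sec:main}:
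\begin{itemize}
\item[(A)] we find the weights, and the dimension, of the Shalika families through any refinement;
\item[(B)] we decide when the family through a spin refinement is \'etale over weight space;
\item[(C)] we construct a $p$-adic $L$-function on that family in tame level 1, and prove an interpolation formula at the given refinement, whatever its slope.
\end{itemize}

\subsection{Set-up and previous work}

Let $G=\GL_{2n}$. We write RACAR for `regular algebraic cuspidal automorphic representation', and RASCAR for a RACAR of $G(\A)$ with a Shalika model. Let $\pi$ be a RASCAR of weight $\lambda$ and purity weight $\sw=\lambda_i+\lambda_{2n+1-i}$. Its Shalika character is $\eta=\eta_0|\cdot|^{\sw}$ with $\eta_0$ of finite order, and we keep $\eta_0$ fixed throughout. Let $\rho_\pi$ be the $p$-adic Galois representation of $\pi$.

Suppose that $\pi_p$ is spherical with regular Satake parameter. A \emph{refinement} $\tpi$ is then an ordering $(\varphi_1,\dots,\varphi_{2n})$ of the eigenvalues of crystalline Frobenius on $\rho_\pi$. By \cite[Prop.~1.3]{AG94} there is a unique involution $\tau$ of $\{1,\dots,2n\}$, without fixed points, such that
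\begin{equation}\label{eq:tau}
\varphi_i\,\varphi_{\tau(i)}=\eta_0(p)\,p^{-\sw-1}\qquad\text{for all }i.
\end{equation}
Put
\[
X(\tpi)=\big\{1\le r\le n\ :\ \tau(\{1,\dots,r\})=\{2n+1-r,\dots,2n\}\big\}.
\]
The refinement is \emph{spin} if $X(\tpi)=\{1,\dots,n\}$. In the language of \cite{BGW}, $X(\tpi)$ is the set $X_P$ of the parabolic $P$ for which $\tpi$ is optimally $P$-spin.

Let $\sE$ be the Iwahori level eigenvariety of $G$ over the $(n+1)$-dimensional pure weight space $\sW_0$. A \emph{Shalika point} of $\sE$ is one attached to a refined RASCAR with our fixed $\eta_0$. The closest earlier results are the following.
\begin{itemize}
\item[--] Let $\tpi$ be spin of \emph{non-critical slope}, with $\lambda_n>\lambda_{n+1}$. By \cite[Thms.~A, A$'$, B]{BDGJW}, $\sE$ is \'etale over $\sW_0$ at $\tpi$, Shalika points are dense near $\tpi$, and in tame level 1 there is an $(n+2)$-variable $p$-adic $L$-function. That work builds on the two-dimensional parahoric families of \cite{BDW}, which also require non-criticality.
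\item[--] Barrera Salazar, Graham and Williams \cite[Thm.~A]{BGW} bounded the dimension of a symplectic family through an arbitrary $\tpi$ by $\#X(\tpi)+1$. They showed that the bound is attained in regular weight and \emph{non-critical slope}, and conjectured that every symplectic family through $\tpi$ attains it \cite[Conj.~B]{BGW}.
\item[--] Xiang \cite{Xia18} used twisted traces to deform essentially self-dual eigensystems, which here means spin refinements, in classical families. This does not address the other refinements, the ramification of the weight map, or $p$-adic $L$-functions.
\item[--] For definite unitary groups, the geometry at critical points was studied by Bergdall \cite{Ber20} and by Breuil, Hellmann and Schraen \cite{BHS19}, following Chenevier \cite{Che11} in the non-critical case.
\end{itemize}

\subsection{New input}

The method of \cite{BDW,BDGJW} rests on \emph{evaluation maps}. These are functionals on overconvergent cohomology in degree $t=n^2+n-1$ that interpolate Friedberg--Jacquet periods, and they exist at every slope. What is missing at critical slope is a class to apply them to, that is, an overconvergent lift of the classical class of $\tpi$. The obstruction to such a lift lies in degrees above $t$, where the cohomology is not known to vanish.

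We construct a lift directly (Theorem \ref{thm:lift}). As in Mahnkopf's work on special values \cite{Mah05}, we start from an Eisenstein class on $\GL_{2n-1}$ induced from $\GL_2^{n-1}\times\GL_1$, whose pushforward to $G$ has degree exactly $t$. We take this class to be ordinary, so that it moves in a family, and push the family forward. The pushforward does not commute with the Hecke operators at $p$, and so can have components of any slope. Its component at $\tpi$ is a product of local integrals and of $L$-values at points with real part at least $1$. We show that all the factors can be made non-zero.

The evaluation of this lift is a unit near $\lambda$. At a dominant weight it depends only on the classical specialisation of the lift, which is therefore non-zero. So we obtain classical points in \emph{every} nearby dominant weight, without appeal to a classicality theorem. These weights include the walls over which the families through non-spin refinements live.

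\subsection{Main results}\label{sec:main}

We impose the following conditions on $\pi$. None of them involves the refinement.
\begin{itemize}
\item[(H1)] The weight is regular: $\lambda_1>\dots>\lambda_{2n}$.
\item[(H2)] $\pi_p$ is spherical, with regular Satake parameter.
\item[(H3)] $\rho_\pi$ is irreducible.
\end{itemize}
Fix any tame level $K^p\subset G(\widehat\Z^p)$ at which $\pi$ has non-zero fixed vectors. For a polydisc $\Omega\subset\sW_0$ centred at $\lambda$ and a set $X\subset\{1,\dots,n\}$, let $\Omega^X\subset\Omega$ be the locus where
\[
\kappa_r-\kappa_{r+1}=\lambda_r-\lambda_{r+1}\qquad\text{for all }r\in\{1,\dots,n\}\setminus X,
\]
weights being written additively. It has dimension $\#X+1$.

\begin{thmintro}\label{thm:A}
Let $\pi$ be a RASCAR satisfying \textup{(H1--3)}. Let $\tpi$ be any refinement of $\pi$, and put $X=X(\tpi)$. Then $\tpi$ defines a point $x$ of $\sE$. For all sufficiently small $\Omega$, the connected component $\sU$ of $x$ over $\Omega$ has the following properties.
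\begin{enumerate}[(i)]
\item A dominant integral weight $\lambda'\in\Omega$ is the weight of a Shalika point of $\sU$ if and only if $\lambda'\in\Omega^X$.
\item Let $\sC\subset\sU$ be the Zariski closure of the Shalika points, with its reduced structure. Every irreducible component of $\sC$ contains $x$, maps onto $\Omega^X$, and has dimension $\#X+1$.
\end{enumerate}
\end{thmintro}

Now let $\tpi$ be spin, so that $\sC$ has dimension $n+1$. The refinement defines a flag in $D_{\mathrm{cris}}(\rho_\pi)$. Its position relative to the Hodge flag is an element $w_{\tpi}$ of the Weyl group of $\mathrm{GSp}_{2n}$, normalised so that $w_{\tpi}=1$ means general position (see \S\ref{sec:ram}). Non-critical slope implies $w_{\tpi}=1$, but not conversely.

\begin{thmintro}\label{thm:B}
In Theorem \ref{thm:A}, suppose that $\tpi$ is spin.
\begin{enumerate}[(i)]
\item The weight map $\sC\to\Omega$ is \'etale at $x$ if and only if $w_{\tpi}=1$. If $w_{\tpi}\ne1$, then $\sE\to\sW_0$ is not \'etale at $x$ either.
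\item If $w_{\tpi}$ is a product of distinct simple reflections, then $\sC$ is smooth at $x$.
\end{enumerate}
\end{thmintro}

Let $\sX$ be the rigid space of characters of $\Z_p^\times$, and let $\Crit(\lambda)=\{j\in\Z:-\lambda_n\le j\le-\lambda_{n+1}\}$. For $j\in\Crit(\lambda)$ and $\chi$ of conductor $p^\beta>1$, put
\[
\cI(\tpi,\chi,j)=\gamma\cdot e_p(\tpi,\chi,j)\cdot e_\infty(\pi,\chi,j)\cdot\frac{L^{(p)}(\pi\otimes\chi,j+\frac12)}{\Omega_\pi^\pm},\qquad \pm1=\chi(-1)(-1)^j.
\]
The constant $\gamma$, the Coates--Perrin-Riou factors and the periods are those of \cite[\S12.4]{BDGJW}, and all are non-zero.

Since $\sC$ may ramify over $\Omega$, the $p$-adic $L$-function is naturally a section of the dualising module $\omega_{\sC}=\mathrm{Hom}_{\cO_\Omega}(\cO_{\sC},\cO_\Omega)$. A section $\cL$ of $\omega_{\sC}$ over $\sC\times\sX$ is an $\cO_\Omega$-linear map $a\mapsto\langle\cL,a\rangle$ from $\cO_{\sC}$ to $\cO(\Omega\times\sX)$. At a point $y$ where $\sC$ is \'etale, the trace trivialises $\omega_{\sC}$, so $\cL$ has a value $\cL(y,-)$.

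\begin{thmintro}\label{thm:C}
In Theorem \ref{thm:A}, suppose that $\tpi$ is spin and that $K^p=G(\widehat\Z^p)$. There is a section $\cL_p^{\sC}$ of $\omega_{\sC}$ over $\sC\times\sX$ with the following properties.
\begin{enumerate}[(i)]
\item For each Shalika point $y\in\sC$ of non-critical slope there are constants $c_y^\pm$ such that
\[
\cL_p^{\sC}(y,\xi)=c_y^\pm\cdot L_p(\tpi_y,\xi)\qquad\text{for all $\xi\in\sX$ with $\xi(-1)=\pm1$,}
\]
where $L_p(\tpi_y)$ is the $p$-adic $L$-function of \cite{BDGJW}. Such $y$ are Zariski-dense in $\sC$, and $c_y^\pm\ne0$ outside a nowhere dense Zariski-closed subset.
\item For all $a\in\cO_{\sC}$, all $j\in\Crit(\lambda)$ and all $\chi$ of conductor $p^\beta>1$,
\[
\langle\cL_p^{\sC},a\rangle(\lambda,\chi z^j)=a(x)\cdot\cI(\tpi,\chi,j).
\]
\item Suppose that $\sC$ is smooth at $x$. Then $\omega_{\sC}$ is free, and a basis identifies $\cL_p^{\sC}$ with a rigid function on $\sC\times\sX$. On the scheme-theoretic fibre of $\sC$ over $\lambda$ we have
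\[
\cL_p^{\sC}(-,\chi z^j)=\cI(\tpi,\chi,j)\cdot\mathfrak s,
\]
where $\mathfrak s$ generates the socle of the ring of that fibre and is independent of $\chi$ and $j$. If $w_{\tpi}=1$, we may take $\mathfrak s=1$, and every $c_y^\pm$ is non-zero. If $w_{\tpi}\neq1$, then $\cL_p^{\sC}(x,\chi z^j)=0$ for all such $\chi$ and $j$.
\end{enumerate}
\end{thmintro}

Thus the usual interpolation formula persists at critical slope when $w_{\tpi}=1$. At a smooth ramified point the $L$-values are recovered by a differential operator along the fibre, as they are by Bella\"iche's secondary $p$-adic $L$-functions when $n=1$.

\subsection{Examples}

Let $\pi$ be the $(2n-1)$-st symmetric power lift of Ramanujan's $\Delta$ \cite{NT21}, and take $p=11$, an ordinary prime. Conditions (H1--3) hold, and the tame level is 1. The theorems of \cite{BDGJW} apply to a single refinement of $\pi$. Theorem \ref{thm:A} applies to all $(2n)!$ refinements, and Theorems \ref{thm:B} and \ref{thm:C} to all $2^nn!$ spin refinements.

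Ramification does occur. Suppose that a RASCAR of regular weight is induced from a character of a CM field in which $p$ splits completely. Then $\rho_\pi$ is a sum of characters locally at $p$, and $w_{\tpi}$ runs through the whole Weyl group as $\tpi$ runs through the spin refinements.

\subsection{Remarks on assumptions}

Conditions (H1) and (H3) are what we pay for removing the slope hypothesis; at non-critical slope, \cite{BDGJW} needs only $\lambda_n>\lambda_{n+1}$ in their place. Both already appear in the theorem on families in \cite{BDW}, and (H1) appears in \cite{BGW}. Without (H1), some of the $L$-values in our argument become central, and we cannot show that they are non-zero. Condition (H3) excludes Eisenstein cohomology near $x$, and conjecturally it always holds. It is known if some $\pi_\ell$ is essentially square-integrable \cite{TY07}, and for any given $\pi$ it holds for a set of primes $p$ of positive density \cite{PT15}. We apply it through Scholze's theorem on torsion classes \cite{Sch15}, whose proof over $\Q$ uses Arthur's endoscopic classification.

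The conjecture of \cite{BGW} also asserts that the families are transfers from eigenvarieties of $\mathrm{GSpin}_{2n+1}$. We prove only its assertion about dimension. At critical slope we do not exclude further components or nilpotents in $\sE$, which is why Theorem \ref{thm:B} concerns $\sC$. Finally, the section in Theorem \ref{thm:C} depends on a choice of lift, and we make no claim of uniqueness.

\subsection{Structure of the paper}

Part I is automorphic. In \S\ref{sec:setup} we fix notation and recall the evaluation maps, and in \S\ref{sec:RS} we show that Rankin--Selberg classes detect every refinement. Part II is $p$-adic. We construct overconvergent lifts in \S\ref{sec:lifts}, and prove Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} in \S\ref{sec:families}, \S\ref{sec:ram} and \S\ref{sec:L} respectively.

\part{Automorphic Results}

\section{Set-up and notation}\label{sec:setup}

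\subsection{Weights and refinements}

We follow the normalisations of \cite{BDGJW}. Fix an isomorphism $\C\cong\overline\Q_p$, and let $L/\Q_p$ be a finite extension, enlarged when necessary. For a dominant weight $\lambda$, let $V_\lambda$ be the space of algebraic functions on $G$ with $f(\bar bg)=\lambda(\bar b)f(g)$ for lower triangular $\bar b$. Its dual is $V_{\lambda^\vee}$, where $\lambda^\vee=(-\lambda_{2n},\dots,-\lambda_1)$. A RACAR has weight $\lambda$ if it is cohomological for $V_\lambda^\vee$. We put
\[
k_i=\lambda_i+n+1-i.
\]

Let $\Iw\subset G(\Z_p)$ be the upper triangular Iwahori subgroup, and let $K=K^p\Iw$. Let $S\ni p$ be a finite set of primes outside which $K$ is hyperspecial. Write $\cH^S$ for the spherical Hecke algebra over $\Z_p$ away from $S$, and put $\cH=\cH^S[U_{p,1}^\circ,\dots,U_{p,2n}^\circ]$, with the integrally normalised operators at $p$.

If $\pi_p$ is a subquotient of the unramified principal series $\mathrm{Ind}(\theta_1,\dots,\theta_{2n})$, put $\varphi_i=p^{-1/2}\theta_i(p)$. Each eigensystem in $\pi_p^{\Iw}$ comes from an ordering of the $\varphi_i$, by
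\begin{equation}\label{eq:u}
U_{p,r}^\circ\longmapsto u_1\cdots u_r,\qquad u_i=p^{k_i}\varphi_i .
\end{equation}
For such a RACAR, (H2) is equivalent to $\varphi_i/\varphi_j\notin\{1,p\}$ for $i\ne j$. In that case $\pi_p^{\Iw}$ is a direct sum of eigenlines, one for each ordering. The slope is \emph{non-critical} if $v_p(u_1\cdots u_r)<k_r-k_{r+1}$ for all $r<2n$.

\subsection{Galois representations}

Every RACAR of a general linear group over $\Q$ has a semisimple $p$-adic Galois representation matching its Satake parameters \cite{HLTT16,Sch15}. For $G$ we normalise it so that a geometric Frobenius at $\ell\notin S$ has eigenvalues $\ell^{-1/2}\theta_i(\ell)$. Its trace is then the eigenvalue of an operator $t_\ell\in\cH^S$.

If $\pi$ is a RASCAR, then $\rho_\pi$ is symplectic with multiplier $\eta_0\chi_{\mathrm{cyc}}^{\sw+1}$, and its Weil--Deligne representations are pure. If also $\pi_p$ is spherical, then $\rho_\pi$ is crystalline at $p$, with Frobenius eigenvalues $\varphi_i$ and Hodge--Tate weights $k_i$; here $\chi_{\mathrm{cyc}}$ has weight $1$. For these facts see \cite[Thm.~2.1.1]{BLGGT}.

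\subsection{Cohomology and the eigenvariety}\label{sec:eigen}

Let $S_K=G(\Q)\backslash G(\A)/KK_\infty^\circ$, where $K_\infty^\circ=\R_{>0}\mathrm{SO}(2n)$. It has dimension $n^2+t$. The component group at infinity splits its cohomology into $\pm$-parts. For a RACAR $\pi$ we have
\[
H^t_c(S_K,\sV_\lambda^\vee)^\pm_\pi=H^t(S_K,\sV_\lambda^\vee)^\pm_\pi\cong\pi_f^K .
\]
A subscript $\tpi$ denotes the part on which $\cH$ acts through \eqref{eq:u}.

By $\Omega$ we always mean a closed polydisc in $\sW_0$ centred at $\lambda$, in the coordinates $\kappa_r-\kappa_{r+1}$ $(1\le r\le n)$ and $\kappa_{n+1}$. Let $\mathcal A_\Omega$ be the space of locally analytic functions $\Iw\to\cO_\Omega$ that transform on the left, under lower triangular matrices, by the universal character. Let $\sD_\Omega$ be the local system attached to its dual. For dominant $\lambda'\in\Omega$, specialisation followed by restriction to $V_{\lambda'}$ gives a Hecke-equivariant map
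\[
\cl_{\lambda'}:H^\bullet_?(S_K,\sD_\Omega)\longrightarrow H^\bullet_?(S_K,\sV_{\lambda'}^\vee),\qquad ?\in\{\varnothing,c\}.
\]

Fix $h$ at least as large as the slopes of all refinements of $\pi$. For small $\Omega$, the slope $\le h$ parts of the ordinary, compactly supported and boundary cohomology are computed by perfect complexes of $\cO_\Omega$-modules whose formation commutes with base change \cite{Urb11,Han17}. As in \cite[\S13.1]{BDGJW}, the piece of $\sE$ over $\Omega$ is the spectrum of the image of $\cH\otimes\cO_\Omega$ in $\mathrm{End}\,H^t_c(S_K,\sD_\Omega)^{\le h}$. It is finite over $\Omega$.

Let $x$ be a point of this piece over $\lambda$, and let $\sU$ be its connected component. For small $\Omega$, the point $x$ is the only point of $\sU$ over $\lambda$, and as $\Omega$ shrinks the sets $\sU$ form a basis of neighbourhoods of $x$. The elements of $\cH$ define functions bounded by $1$, so
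\begin{equation}\label{eq:close}
\sup\big\{|T(y)-T(x)|_p\ :\ T\in\cH,\ y\in\sU\big\}\longrightarrow0\qquad\text{as $\Omega$ shrinks.}
\end{equation}
We write $M=M^+\oplus M^-$ for the direct summand of $H^t_c(S_K,\sD_\Omega)^{\le h}$ supported on $\sU$.

\subsection{Evaluation maps}

We use the evaluation maps only through the following properties. Here and below, $\chi$ denotes a finite order character of conductor $p^\beta>1$.

\begin{proposition}[\cite{BDGJW}]\label{prop:ev}
There is an $\cO_\Omega$-linear map $\Ev^\Omega:H^t_c(S_K,\sD_\Omega)^{\le h}\to\cO(\Omega\times\sX)$, compatible with base change in $\Omega$. For each dominant $\lambda'\in\Omega$, each $j\in\Crit(\lambda')$ and each $\chi$, there is a functional $\cE^j_\chi$ on $H^t_c(S_K,\sV_{\lambda'}^\vee)$. These satisfy:
\begin{enumerate}[(i)]
\item $\Ev^\Omega(\Phi)(\lambda',\chi z^j)=\cE^j_\chi(\cl_{\lambda'}\Phi)$.
\item If $\cE_\chi^j$ is non-zero on the $\pi'$-part of the cohomology for a RACAR $\pi'$, then $\pi'$ is a RASCAR with character $\eta_0|\cdot|^{\sw'}$, where $\sw'$ is its purity weight.
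\item Let $\pi$ be a RASCAR satisfying \textup{(H2)}, and let $\tpi$ be spin. If $K^p$ is small enough and $L^{(p)}(\pi\otimes\chi,j+\frac12)\ne0$, then $\cE_\chi^j$ is non-zero on $H^t_c(S_K,\sV_\lambda^\vee)_{\tpi}$.
\item Let $\tpi$ be as in \textup{(iii)}, of tame level $1$. The lines $H^t_c(S_K,\sV_\lambda^\vee)^\pm_{\tpi}$ have bases $\phi_{\tpi}^\pm$ such that $\cE_\chi^j(\phi_{\tpi}^\pm)$ is $\cI(\tpi,\chi,j)$ if $\chi(-1)(-1)^j=\pm1$, and is $0$ otherwise.
\end{enumerate}
\end{proposition}

Our $\Ev^\Omega$ is the map $\Ev^{\Omega,\eta_0}_{B,\beta}\circ(U_p^\circ)^{-\beta}$ of \cite[\S12.3--12.4]{BDGJW}, which is independent of $\beta$, multiplied by the Dirac measure introduced there. We have normalised $\cE^j_\chi$ to match. Part (i) is in \S12.3 of that paper, part (ii) in \S4.2, and parts (iii) and (iv) in \S8 and \S12.4. Part (iii) is written out there in tame level 1. Its proof factors $\cE_\chi^j$ into local zeta integrals, and at a ramified prime one inserts a test vector from \cite{FJ93}, as in \cite[\S5]{BDW}. None of these arguments uses a condition on the slope.

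If $\tpi$ in (iv) has non-critical slope, then $H^t_c(S_K,\sD_\lambda)^\pm_{\tpi}$ is a line, spanned by the lift $\Phi_{\tpi}^\pm$ of $\phi^\pm_{\tpi}$. In this case $L_p(\tpi)=\Ev^{\{\lambda\}}(\Phi^+_{\tpi}+\Phi^-_{\tpi})$ by definition.

\section{Rankin--Selberg classes}\label{sec:RS}

In this section $\pi$ is a RASCAR satisfying (H1) and (H2). Let $G'=\GL_{2n-1}$, embedded in $G$ by $g\mapsto\mathrm{diag}(g,1)$. Objects attached to $G'$ carry a prime. Put
\[
\mu=(\lambda_1,\dots,\lambda_{2n-1}),\qquad q=n^2-n.
\]
Restriction of functions is a $G'$-surjection $V_\lambda\to V_\mu$. For neat $K$ and $K'\subset K\cap G'(\A_f)$, let
\[
S'_{K'}=G'(\Q)\backslash G'(\A)/K'\,\mathrm{SO}(2n-1).
\]
This is the product of $\R_{>0}$ with the usual locally symmetric space, and has dimension $n^2+q$. The natural map $\iota:S'_{K'}\to S_K$ is a proper map of oriented manifolds. Pushforward in Borel--Moore homology gives
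\[
\iota_*:H^q(S'_{K'},\sV_\mu^\vee)\longrightarrow H^t(S_K,\sV_\lambda^\vee).
\]
Our aim is to find an ordinary Eisenstein class whose image has a non-zero component at $\tpi$.

\subsection{An ordinary Eisenstein representation}

Let $g_j=\lambda_j+n-j$ for $1\le j\le 2n-1$, so that $(g_j)$ is the infinitesimal character of $V_\mu$. Fix an imaginary quadratic field $E$ in which $p=\mathfrak p\bar{\mathfrak p}$ splits. For $j<n$, choose a Hecke character $\xi_j$ of $E$, unramified above $p$, with $\xi_{j,\infty}(z)=z^{g_j}\bar z^{g_{2n-j}}$. Let $\sigma_j$ be its automorphic induction, a cuspidal representation of $\GL_2(\A)$. Let $\sigma_n$ be the product of $|\cdot|^{g_n}$ with a Dirichlet character unramified at $p$. Since $\lambda$ is pure,
\begin{equation}\label{eq:e}
\sigma_j=\sigma_j^u\otimes|\cdot|^{\sw/2+e_j},\qquad e_j=\tfrac12(\lambda_j-\lambda_{j+1})\ge\tfrac12\qquad(1\le j\le n),
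\end{equation}
with $\sigma_j^u$ unitary and tempered. Similarly $\pi=\pi^u\otimes|\cdot|^{\sw/2}$.

Let $\sigma$ be the normalised induction to $G'(\A)$ of the $\sigma_j$, arranged in order of decreasing $e_j$. The Satake parameters of $\sigma_p$ can be ordered as $\nu=(\nu_1,\dots,\nu_{2n-1})$ with $v_p(\nu_j)=-g_j$. These valuations differ by at least $2$, so $\sigma_p$ is irreducible. The normalised eigenvalues $\prod_{j\le r}p^{g_j}\nu_j$ are units, so the corresponding refinement $\tilde\sigma$ is ordinary.

\begin{lemma}\label{lem:eis}
\begin{enumerate}[(i)]
\item The Eisenstein series is holomorphic at $\sigma$. Its Whittaker coefficient is a non-zero product of local Whittaker functionals.
\item The generalised eigenspace $H^\bullet(S'_{K'},\sV_\mu^\vee)_\sigma$ for the spherical Hecke algebra is concentrated in degree $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
No two $\sigma_j$ are twists of one another, as one sees at infinity. So for $i\ne j$ the completed $L$-function $L(s,\sigma_i^u\times\sigma_j^{u\vee})$ is entire, and has no zero in $\mathrm{Re}(s)\ge1$ \cite{JS81,Sha81}. The constant terms of the Eisenstein series are built from the ratios $L(s)/L(1+s)$ at points $s=e_i-e_j\ge0$, and from normalised intertwining operators, which are holomorphic there \cite{MW89}. This gives holomorphy. The Whittaker coefficient is a product of local Jacquet integrals. The unramified places together contribute the inverse of a product of partial $L$-values at the points $1+e_i-e_j$, which is non-zero \cite{Sha81}.

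For (ii), use Franke's theorem \cite[Thm.~18]{Fra98} to compute the cohomology with automorphic forms. By \cite{JS81}, only forms with cuspidal support $\{\sigma_1,\dots,\sigma_n\}$ contribute to the eigenspace. No residual representation of a Levi subgroup has this support \cite{MW89}, and no non-trivial permutation of the $\sigma_j$ fixes it. Hence Franke's filtration \cite[Thm.~14]{Fra98} has a single step, and identifies this space of forms with
\[
\mathrm{Ind}_{P}^{G'}\Big(\bigotimes\sigma_j\otimes\mathrm{Sym}(\check{\mathfrak a}_P^{G'})\Big).
\]
We compute its cohomology as in \cite[Thm.~III.3.3]{BW00}. The infinitesimal character singles out one Kostant representative $w$. The symmetric algebra has $\mathfrak a_P^{G'}$-cohomology only in degree $0$, and each of the $n-1$ discrete series has cohomology only in degree $1$. So everything lies in degree $\ell(w)+n-1$. The index sets $\{j,2n-j\}$ of the blocks are nested, so exactly half of the pairs of indices from different blocks are inversions of $w$. There are $2(n-1)^2$ such pairs. Thus $\ell(w)+n-1=(n-1)^2+n-1=q$.
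\end{proof}

\subsection{The local integral at infinity}

For local Whittaker functions $W$ on $G$ and $W'$ on $G'$, with opposite additive characters, write
\[
Z_v(s,W\otimes W')=\int_{N'(\Q_v)\backslash G'(\Q_v)}W(\mathrm{diag}(g,1))\,W'(g)\,|\det g|^{s-1/2}\,dg,
\]
where $N'$ is the upper unipotent subgroup. The weight $\mu$ need not be pure, so we reduce to Sun's theorem for trivial coefficients. The reduction is the one used by Li, Liu and Sun \cite{LLS24}; see also \cite{JLS}.

For a dominant weight $a$ of $G$, let $I_a$ be the space of smooth functions on $G(\R)$ with $f(\bar bg)=a(\bar b)f(g)$. It is the normalised induction, from the lower Borel, of the characters $x^{a_i}|x|^{n+1/2-i}$. Define $I'_a$ for $G'$ in the same way, with characters $x^{a_j}|x|^{n-j}$, and twist it by $\epsilon\circ\det$, where $\epsilon\in\{1,\mathrm{sgn}\}$. A principal series has a unique generic constituent, and the generic constituent of a standard module is a subrepresentation \cite[\S2]{Jac09}. Since $I_a$ and $I'_a$ are dual to standard modules, their generic constituents $J_a$ and $J'_a$ are quotients.

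To identify these, call $k+e\bmod 2$ the parity of $|x|^k\mathrm{sgn}^e$. Take two characters of opposite parity whose exponents differ by a non-zero integer. Their induction to $\GL_2(\R)$ has an essentially discrete series constituent, which is unchanged if the parities are exchanged. So for given distinct exponents, congruent modulo $\Z$, the generic constituent of a principal series depends only on the number of characters of each parity. In $I_a$ and $I_a'$ the parities alternate. Hence:
\begin{itemize}
\item[--] $J_0$ and $J_0'$ are the tempered representations with cohomology for trivial coefficients;
\item[--] $J_{\lambda^\vee}=\pi_\infty^\vee$;
\item[--] $J'_\mu\subset\sigma_\infty$ for one value of $\epsilon$, which changes with the sign of $\sigma_n$.
\end{itemize}

Multiplication of functions gives maps $I_0\otimes V_{\lambda^\vee}\to I_{\lambda^\vee}$ and $I_0'\otimes V_\mu\to I_\mu'$. Non-generic constituents have smaller Gelfand--Kirillov dimension, which is unchanged on tensoring with a finite-dimensional representation. So the maps descend to the generic quotients, and give
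\begin{equation}\label{eq:transl}
J_0\longrightarrow J_{\lambda^\vee}\otimes V_\lambda,\qquad J'_0\longrightarrow J'_\mu\otimes V_\mu^\vee .
\end{equation}
The pairing $V_\lambda\otimes V_\mu^\vee\to\C$ is a non-zero element $b$ of $(V_{\lambda^\vee}\otimes V_\mu)^{G'}$, which we view as a function on $G\times G'$. Composing \eqref{eq:transl} with this pairing gives multiplication by $b$.

\begin{lemma}\label{lem:infty}
There is a polynomial $R$ with $R(\frac12)\ne0$ such that $Z_\infty(s,b\mathbf f)=R(s)Z_\infty(s,\mathbf f)$ for all $\mathbf f\in J_0\otimes J_0'$.
\end{lemma}

\begin{proof}
Consider the principal series induced from the lower Borels by arbitrary characters $(\omega_i)$ and $(\omega'_j)$, with Whittaker functions given by Jacquet integrals. The group $G'$ has an open orbit on the product of the two flag varieties. Let $\Lambda(s,\mathbf f)$ be the integral of $\mathbf f\cdot|\det|^{s-1/2}$ over this orbit. By \cite[Thm.~1.6]{LLSS23}, for a suitable base point,
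\[
\Lambda(s,\mathbf f)=\pm\prod_{i+j\le 2n}\gamma(s,\omega_i\omega_j')\cdot Z_\infty(s,\mathbf f).
\]
This holds, with $\Lambda$ absolutely convergent, when the real exponent of $\omega_i\omega_j'|\cdot|^s$ is $<1$ for $i+j\le2n$ and $>0$ for $i+j>2n$. That region contains arbitrarily large balls, so it meets its translate by $(\lambda^\vee,\mu)$.

The function $b$ is $G'$-invariant and non-zero at the base point, so $\Lambda(s,b\mathbf f)$ is a fixed non-zero multiple of $\Lambda(s,\mathbf f)$. Multiplication by $b$ multiplies $\omega_i\omega_j'$ by $x^{a_{ij}}$, where $a_{ij}=\lambda_j-\lambda_{2n+1-i}$; this is non-negative for $i+j\le 2n$. If $\omega$ has exponent $k$ and $a\ge0$, then $\gamma(s,\omega)/\gamma(s,x^a\omega)$ is a non-zero constant times $(s+k)(s+k+1)\cdots(s+k+a-1)$. Now continue analytically in the characters \cite{Jac09} to those of $I_0$ and $I_0'$. We obtain the identity with
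\[
R(s)=c\prod_{i+j\le2n}\ \prod_{m=0}^{a_{ij}-1}\big(s+2n+\tfrac12-i-j+m\big),\qquad c\ne0 .
\]
At $s=\frac12$ every linear factor is a positive integer.
\end{proof}

Since $J_0$ and $J'_0$ are tempered, $Z_\infty(s,-)$ is holomorphic at $s=\frac12$ on $J_0\otimes J_0'$. It induces a pairing
\begin{equation}\label{eq:sun}
\wp:H^{n^2}(\mathfrak g,K_\infty^\circ;J_0)\times H^{q}(\mathfrak g',K_\infty'^{\circ};J'_0)\longrightarrow\C ,
\end{equation}
and Sun's theorem \cite{Sun17} states that $\wp\ne0$. The first space is a sum of two lines, one of each sign. The second is a line whose sign changes with $\epsilon$. The pairing is equivariant for the component group, so each line in the first space is detected by one choice of $\epsilon$.

\subsection{The local integral at $p$}

For $\nu\in(\C^\times)^{2n-1}$, consider the unramified principal series of $G'(\Q_p)$ with Satake parameters $\nu$. Order the inducing characters so that the $\Iw'$-fixed vector supported on the big cell is an eigenvector for the refinement $\nu$ \cite[\S7.1]{BDGJW}. Let $W'_\nu$ be the Jacquet integral of this vector. Its values are regular functions of $\nu$, and $W'_\nu(1)\ne0$.

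\begin{lemma}\label{lem:p}
Let $W$ be a non-zero $\Iw$-fixed Whittaker function for $\pi_p^\vee$. Then $\sigma$ can be chosen, with $\sigma_n$ of either prescribed sign, so that its ordinary refinement $\nu$ satisfies $Z_p(\frac12,W\otimes W_\nu')\ne0$.
\end{lemma}

\begin{proof}
Since $\pi_p^u$ is tempered, $z(\nu)=Z_p(\frac12,W\otimes W'_\nu)$ converges to a holomorphic function on the domain $0<|\nu_j|<p^{-\sw/2}$. We first show that $z$ is not identically zero.

Suppose that it is. Let $W_m$ be the restriction of $W$ to $\{g\in G'(\Q_p):|\det g|=p^{-m}\}$. It has compact support modulo $N'(\Q_p)$. By scaling $\nu$ we see that $\int W_mW'_\nu=0$ for all $m$ and all $\nu$. For generic $\nu$, the functions $W'_{v\nu}$ with $v\in S_{2n-1}$ are non-zero eigenvectors with distinct eigenvalues in a single Whittaker model, so they span its $\Iw'$-invariants. As $W_m$ is right $\Iw'$-invariant, it is orthogonal to that whole Whittaker model. By continuity the same holds for all $\nu$.

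Every generic irreducible representation with $\Iw'$-fixed vectors is a quotient of an unramified principal series, so its Whittaker model is among these. And $W_m$ is automatically orthogonal to Whittaker models with no $\Iw'$-fixed vectors. By the completeness of Whittaker functions \cite[\S3]{JPSS81}, $W_m=0$ for all $m$. So $W$ vanishes on $G'(\Q_p)$, which contradicts the injectivity of the Kirillov model.

By \eqref{eq:e}, the parameter $\nu$ of any initial choice of $\sigma$ lies in our domain. A non-zero holomorphic function cannot vanish on the real torus $\nu\cdot(S^1)^{2n-1}$. Now twist the $\xi_j$ by finite order characters of conductor prime to $p$, and twist $\sigma_n$ by even Dirichlet characters of conductor prime to $p$. No ideal $\mathfrak p^a\bar{\mathfrak p}^{a'}\ne(1)$ is trivial in every ray class group of conductor prime to $p$, and likewise for powers of $p$ over $\Q$. So the resulting parameters are dense in this torus, and $z$ is non-zero at one of them.
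\end{proof}

\subsection{Non-vanishing of the global class}

\begin{proposition}\label{prop:RS}
Let $\tpi$ be any refinement of $\pi$, and fix a sign. There exist $\sigma$ as above, neat levels $K$ and $K'$ that are Iwahori at $p$, and a class $\phi_\sigma\in H^q(S'_{K'},\sV_\mu^\vee)_{\tilde\sigma}$, such that $\iota_*\phi_\sigma$ has a non-zero component in $H^t(S_K,\sV_\lambda^\vee)^\pm_{\tpi}$.
\end{proposition}

\begin{proof}
Let $W_p\in(\pi_p^\vee)^{\Iw}$ be a non-zero vector annihilating every eigenline of $\pi_p^{\Iw}$ other than that of $\tpi$. Let $\zeta$ span the line in $H^{n^2}(\mathfrak g,K_\infty^\circ;J_0)$ whose sign is Poincar\'e dual to the given one. Choose $\epsilon$ and $\zeta'$ with $\wp(\zeta,\zeta')\ne0$ in \eqref{eq:sun}. Choose $\sigma$ by Lemma \ref{lem:p}, with the sign of $\sigma_n$ matching $\epsilon$, and let $W'_p=W'_\nu$.

Enlarge $S$ so that $\sigma$ is unramified outside $S$. At $\ell\notin S$ take spherical vectors. At $\ell\in S\setminus\{p\}$, take $W_\ell'$ with $W'_\ell(1)\ne0$, and take $W_\ell$ with small support about $1$ in the Kirillov model, so that $Z_\ell$ is a non-zero constant. Choose $K$ and $K'$ small enough away from $p$ to fix these vectors.

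By \eqref{eq:transl} and Lemma \ref{lem:eis}(i), $\zeta'\otimes W_f'$ defines a closed form of moderate growth on $S'_{K'}$. Let $\phi_\sigma$ be its class. Likewise $\zeta\otimes W_f$ defines a rapidly decreasing closed form on $S_K$, and hence a class $\phi^\vee\in H_c^{n^2}(S_K,\sV_\lambda)$. The pairing $\langle\iota_*\phi_\sigma,\phi^\vee\rangle$ is the integral of the product of these forms over $S'_{K'}$. It is thus a finite sum of global Rankin--Selberg integrals at $s=\frac12$. These unfold using only the cuspidality of $\pi^\vee$ (cf.\ \cite{Mah05}). By Lemmas \ref{lem:eis}(i) and \ref{lem:infty}, the pairing is a non-zero multiple of
\[
R(\tfrac12)\,\wp(\zeta,\zeta')\cdot\prod_{\ell\in S}Z_\ell(\tfrac12,W_\ell\otimes W'_\ell)\cdot\prod_{j=1}^nL^S\big(\tfrac12+e_j,\ \pi^{u\vee}\times\sigma^u_j\big).
\]
By \eqref{eq:e} we have $\frac12+e_j\ge1$, and each $\sigma_j$ has degree less than $2n$. So the $L$-values are finite and non-zero \cite{JS81,Sha81}. The other factors are non-zero by construction. Finally, $\phi^\vee$ annihilates every component of $H^t(S_K,\sV_\lambda^\vee)$ other than the one in the statement.
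\end{proof}

\part{$p$-adic Variation}

For the rest of the paper, $\pi$ is a RASCAR satisfying (H1--3).

\section{Overconvergent lifts}\label{sec:lifts}

\subsection{The boundary}

Let $\Gamma_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. By (H3), we can choose $\gamma_1,\dots,\gamma_{4n^2}\in\Gamma_S$ whose images under $\rho_\pi$ form a basis of the matrix algebra. For a $2n$-dimensional representation $\rho$, or a determinant in the sense of \cite{Che14}, put
\begin{equation}\label{eq:disc}
\mathrm{disc}(\rho)=\det\big(\tr\rho(\gamma_i\gamma_j)\big)_{i,j}.
\end{equation}
Then $\mathrm{disc}(\rho_\pi)\ne0$, whereas $\mathrm{disc}$ vanishes on every reducible representation over a field.

The next lemma is a characteristic zero version of an argument of Newton and Thorne \cite[Thm.~4.2]{NT16}; compare also \cite{AC24}.

\begin{lemma}\label{lem:boundary}
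The $\cH^S$-eigensystem of $\pi$ does not occur in the cohomology $H^\bullet(\partial S_K,\sD_\lambda)^{\le h}$ of the Borel--Serre boundary.
\end{lemma}

\begin{proof}
We may enlarge $S$ and assume that $K$ is neat. By Chebotarev, choose primes $\ell(i,j,m)$ whose Frobenius classes converge to the class of $\gamma_i\gamma_j$ as $m\to\infty$. Put $d_m=\det(t_{\ell(i,j,m)})_{i,j}\in\cH^S$. The eigenvalue of $d_m$ on $\pi$ tends to $\mathrm{disc}(\rho_\pi)$.

We claim that there is an integer $c$, depending only on $n$, with the following property: for every finite $\Z_p[\Iw]$-module $F$ with continuous action, $d_m^c$ kills $H^\bullet(\partial S_K,F)$ for all large $m$.

Use the stratification of the boundary, the fibration of each stratum over the locally symmetric space of a proper Levi subgroup, and the Hochschild--Serre and K\"unneth spectral sequences, as in \cite[\S3--4]{NT16}. These give a filtration of $H^i(\partial S_K,F)$ whose length is bounded in terms of $n$. On each graded piece, $\cH^S$ acts through its Satake transform to a proper Levi subgroup, and through the Hecke algebras of the cohomology of the factors of that Levi, with constant $p$-power torsion coefficients and level hyperspecial outside $S$.

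By \cite[Thm.~5.4.1]{Sch15}, each of these finite Hecke algebras carries a continuous determinant of $\Gamma_S$ with the expected characteristic polynomials of Frobenius, modulo an ideal whose nilpotence degree is bounded in terms of $n$. So, modulo such an ideal, $t_\ell$ acts as the trace of Frobenius in a product $D_1D_2$ of two determinants of positive dimension. For large $m$, the element $d_m$ therefore acts as $\mathrm{disc}(D_1D_2)$. In the universal ring for pairs of determinants of these dimensions on a free group with $4n^2$ generators, $\mathrm{disc}(D_1D_2)$ vanishes at every geometric point \cite{Che14}. It is thus nilpotent there, and the claim follows.

The slope $\le h$ cohomology can be computed with a Banach module of distributions whose unit ball $D^\circ$ is an inverse limit of finite $\Iw$-modules $F_a$ \cite[\S2.2]{Han17}. Moreover $H^i(\partial S_K,D^\circ)=\varprojlim H^i(\partial S_K,F_a)$. If the eigensystem of $\pi$ occurred, this group would contain a non-torsion eigenvector $v$ for it. By the claim, $d_m^cv\to0$. Hence $\mathrm{disc}(\rho_\pi)^cv=0$, a contradiction.
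\end{proof}

\subsection{The lifting theorem}

\begin{theorem}\label{thm:lift}
Let $\tpi$ be any refinement of $\pi$, and let $K^p$ be any tame level with $\pi_f^K\ne0$. Then $\tpi$ defines a point $x$ of $\sE$. For sufficiently small $\Omega$, the module $M$ of \S\ref{sec:eigen} maps onto the classical eigenspace:
\[
\cl_\lambda:M^\pm\twoheadrightarrow H^t_c(S_K,\sV_\lambda^\vee)^\pm_{\tpi}.
\]
\end{theorem}

\begin{proof}
Fix a sign. We first work at the levels provided by Proposition \ref{prop:RS}. Let $\sD'_\Omega$ be the local system of distributions on $\Iw'$ whose weight is the restriction of the universal character of $\Omega$ to the torus of $G'$. Its fibre at $\lambda$ is $\sD'_\mu$.

\smallskip
\emph{Step 1: the Eisenstein class moves in a family.} As $\tilde\sigma$ is ordinary, the control theorem \cite[Thm.~3.2.5]{Han17} gives
\[
H^\bullet(S'_{K'},\sD'_\mu)_{\tilde\sigma}\cong H^\bullet(S'_{K'},\sV_\mu^\vee)_{\tilde\sigma}.
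\]
By Lemma \ref{lem:eis}(ii), this is concentrated in degree $q$. A perfect complex over a local ring whose fibre is concentrated in one degree is a free module placed in that degree. Apply this to the $\tilde\sigma$-part of the ordinary complex of $\sD'_\Omega$, localised at $\lambda$. After shrinking $\Omega$, we obtain $\Phi_\sigma\in H^q(S'_{K'},\sD'_\Omega)$ specialising to $\phi_\sigma$.

\smallskip
\emph{Step 2: pushforward.} Restriction of functions from $\Iw$ to $\Iw'$ is an $\Iw'$-equivariant map $\mathcal A_\Omega\to\mathcal A'_\Omega$. At $\lambda$ it induces our map $V_\lambda\to V_\mu$. Its dual is a map $\sD'_\Omega\to\iota^*\sD_\Omega$, so we obtain a class
\[
\iota_*\Phi_\sigma\in H^t(S_K,\sD_\Omega)\qquad\text{with}\qquad\cl_\lambda(\iota_*\Phi_\sigma)=\iota_*\phi_\sigma .
\]

\emph{Step 3: change of tame level.} Compose $\cl_\lambda$ with the projection to the $(\tpi,\pm)$-part, and pass to the direct limit over all tame levels. This gives a $G(\A_f^p)$-equivariant map to the irreducible representation $\pi_f^p$. By Step 2 and Proposition \ref{prop:RS} it is non-zero, and hence it is surjective. Now return to the given $K^p$, and take invariants. Since $\cl_\lambda$ is Hecke-equivariant, after shrinking $\Omega$ we get a surjection
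\[
H^t(S_K,\sD_\Omega)^{\le h,\pm}_{\mathfrak m}\twoheadrightarrow H^t(S_K,\sV_\lambda^\vee)^\pm_{\tpi},
\]
where $\mathfrak m\subset\cH\otimes\cO_\Omega$ is the maximal ideal of $\tpi$.

\smallskip
\emph{Step 4: compact supports.} By Lemma \ref{lem:boundary} and Nakayama's lemma, $H^\bullet(\partial S_K,\sD_\Omega)^{\le h}_{\mathfrak m}=0$. So we may replace $H^t$ by $H^t_c$ on both sides. In particular $\mathfrak m$ lies in the support of $H^t_c(S_K,\sD_\Omega)^{\le h}$, and the theorem follows.
\end{proof}

\section{Shalika families}\label{sec:families}

Fix a refinement $\tpi$, and put $X=X(\tpi)$. Let $x$ be the point given by Theorem \ref{thm:lift}, and $\sU$ its connected component.

\subsection{Classical points near $\tpi$}

Part (ii) of the next lemma contains the upper bound of \cite{BGW}. We include the short proof.

\begin{lemma}\label{lem:nearby}
Let $\Omega$ be sufficiently small. Let $y\in\sU$ have dominant weight $\lambda'$, and suppose that its eigensystem occurs in $H^\bullet_c(S_K,\sV_{\lambda'}^\vee)$.
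\begin{enumerate}[(i)]
\item The point $y$ comes from a refined RACAR $\tpi_y$, and $\pi_y$ satisfies \textup{(H1--3)}.
\item If $y$ is a Shalika point, then $X(\tpi_y)=X$ and $\lambda'\in\Omega^X$.
\item If $\lambda'_r-\lambda'_{r+1}\ne\lambda_r-\lambda_{r+1}$ for every $r$, then $\tpi_y$ has non-critical slope.
\end{enumerate}
\end{lemma}

\begin{proof}
By Poincar\'e duality and \cite{Fra98}, the spherical eigensystem of $y$ is that of an isobaric sum of twists of RACARs. So it has a Galois representation $\rho_y$, which is reducible unless the sum has a single term. By \eqref{eq:close} and Chebotarev, $\tr\rho_y$ is uniformly close to $\tr\rho_\pi$. Hence $\mathrm{disc}(\rho_y)\ne0$ in \eqref{eq:disc}. Thus $y$ is cuspidal and satisfies (H3).

Each gap $\lambda'_r-\lambda'_{r+1}$ is non-negative, and is congruent to $\lambda_r-\lambda_{r+1}$ modulo a high power of $p$. So either the two gaps are equal, or the first exceeds any constant fixed in advance; in the second case we say that $r$ has \emph{moved}. This gives (H1). It also gives (iii), since the valuations of the $u_i$ are constant on $\sU$.

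Cut $\{1,\dots,2n\}$ after each $r$ that has moved. By purity the resulting blocks are symmetric under $i\mapsto 2n+1-i$, and $\lambda'-\lambda$ is constant on each. By \eqref{eq:u}, the parameters of $\tpi_y$ are
\[
\varphi_i'=p^{\lambda_i-\lambda_i'}\varphi_i\,\varepsilon_i,\qquad\text{where }\varepsilon_i=u_i(y)/u_i(x)\text{ is close to }1 .
\]
If $i\ne j$ lie in one block, then $\varphi'_i/\varphi'_j$ is close to $\varphi_i/\varphi_j\notin\{1,p\}$. If $i<j$ lie in different blocks, then $\varphi'_i/\varphi_j'$ has large negative valuation. This gives (H2).

Now let $y$ be a Shalika point, with purity weight $\sw'$ and involution $\tau'$. By \eqref{eq:tau}, $\tau'$ reverses the order of the valuations $v_p(\varphi'_i)$, so it maps each block to its mirror image. Hence $(\lambda'-\lambda)_i+(\lambda'-\lambda)_{\tau'(i)}=\sw'-\sw$, and \eqref{eq:tau} for $\tpi_y$ becomes
\[
\varphi_i\varphi_{\tau'(i)}\,\varepsilon_i\varepsilon_{\tau'(i)}=\eta_0(p)p^{-\sw-1}.
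\]
There are only finitely many products $\varphi_i\varphi_j$, so for small $\Omega$ this forces $\tau'=\tau$. Thus $X(\tpi_y)=X$, and every $r\le n$ that has moved lies in $X$.
\end{proof}

\subsection{Spin refinements}

The idea of producing families from the non-vanishing of an evaluation map comes from \cite{BDW}.

\begin{proposition}\label{prop:spin}
Suppose that $\tpi$ is spin and that $\Omega$ is sufficiently small. Then every dominant integral $\lambda'\in\Omega$ is the weight of a Shalika point of $\sU$.
\end{proposition}

\begin{proof}
Fix $\chi$ and put $j=-\lambda_{n+1}$. In the notation of \eqref{eq:e},
\[
L^{(p)}(\pi\otimes\chi,j+\tfrac12)=L^{(p)}(\pi^u\otimes\chi,\tfrac12+e_n)\ne0 .
\]
By Proposition \ref{prop:ev}(iii), $\cE^j_\chi$ is non-zero on the $\tpi$-eigenspace at some tame level $K_1^p$. As $\pi_f^p$ is irreducible, there are a class $\phi\in H^t_c(S_K,\sV_\lambda^\vee)_{\tpi}$ and a Hecke operator $f$ away from $p$, from level $K^p$ to level $K_1^p$, with $\cE^j_\chi(f\phi)\ne0$.

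By Theorem \ref{thm:lift}, choose $\Phi\in M$ with $\cl_\lambda\Phi=\phi$. Define $F\in\cO_\Omega$ by
\[
F(\kappa)=\Ev^\Omega(f\Phi)\big(\kappa,\ \chi z^{-\kappa_{n+1}}\big).
\]
For dominant $\lambda'\in\Omega$, the integer $j'=-\lambda'_{n+1}$ lies in $\Crit(\lambda')$, so Proposition \ref{prop:ev}(i) gives
\[
F(\lambda')=\cE_\chi^{j'}\big(f\,\cl_{\lambda'}\Phi\big).
\]
In particular $F(\lambda)\ne0$, and after shrinking $\Omega$ the function $F$ has no zeros.

The class $\cl_{\lambda'}\Phi$ is a sum of generalised eigenvectors belonging to points of $\sU$ over $\lambda'$. All of them are cuspidal, by Lemma \ref{lem:nearby}(i). Since $F(\lambda')\neq0$, one of them is not killed by $\cE_\chi^{j'}\circ f$. By Proposition \ref{prop:ev}(ii), it belongs to a Shalika point.
\end{proof}

\subsection{Arbitrary refinements}

We pass to the other refinements by switching refinements, as in \cite{BGW}.

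\begin{proof}[Proof of Theorem \ref{thm:A}]
The point $x$ exists by Theorem \ref{thm:lift}, and the `only if' in (i) is Lemma \ref{lem:nearby}(ii).

For the converse, cut $\{1,\dots,2n\}$ after $r$ and after $2n-r$, for each $r\in X$. The involution $\tau$ has no fixed points and maps each block to its mirror image. So there is a permutation $v$, preserving the blocks, such that $\tpi^v=(\pi,(\varphi_{v(i)})_i)$ is spin. Let $x^v$ be the corresponding point of $\sE$.

Let $\lambda'\in\Omega^X$ be dominant. By Proposition \ref{prop:spin} there is a Shalika point $y^v$ of weight $\lambda'$ in the connected component of $x^v$. By Lemma \ref{lem:nearby}, its RASCAR $\pi'$ satisfies (H1--3). Write the refinement of $y^v$ as $(\varphi'_{v(i)})_i$, and let $\tpi'$ be the refinement $(\varphi'_i)_i$ of $\pi'$. Since $\lambda'-\lambda$ is constant on blocks,
\[
u_{v(i)}(\tpi')=p^{k_{v(i)}-k_i}\,u_i(y^v),\qquad u_{v(i)}(x)=p^{k_{v(i)}-k_i}\,u_i(x^v).
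\]
By \eqref{eq:close} at $x^v$, the eigensystem of $\tpi'$ is therefore uniformly close to that of $x$, and in particular has the same slope. By Theorem \ref{thm:lift} applied to $\pi'$, it defines a point of $\sE$. By \eqref{eq:close} at the finitely many other points of slope $\le h$ over $\lambda$, this point lies in $\sU$ once $\Omega$ is small. This proves (i).

For (ii), note that $\sC$ is finite over $\Omega^X$, so $\dim\sC\le\#X+1$. Let $y\in\sC$ be a Shalika point. By Lemma \ref{lem:nearby}, part (i) applies to $\tpi_y$, with the same set $X$. Dominant integral weights are Zariski-dense in every polydisc in $\Omega^X$ about the weight of $y$, so $\sC$ has dimension $\#X+1$ at $y$. Each irreducible component of $\sC$ contains a Shalika point lying on no other component, and so has dimension $\#X+1$. It then maps onto $\Omega^X$, by finiteness. In particular it contains a point over $\lambda$, which must be $x$.
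\end{proof}

\section{Ramification of the weight map}\label{sec:ram}

Now let $\tpi$ be spin. The argument follows those of \cite{Che11,Ber20,BHS19} for unitary groups, with Theorem \ref{thm:A} providing the lower bound on dimension.

\subsection{The two flags}

Let $D=D_{\mathrm{cris}}(\rho_\pi)$, and let $\cF_i\subset D$ be the sum of the eigenlines for $\varphi_1,\dots,\varphi_i$. The Hodge filtration induces on $\cF_i/\cF_{i-1}$ a single Hodge--Tate weight, which we write as $k_{w(i)}$. This defines a permutation $w=w_{\tpi}$, and $w=1$ exactly when the two flags are opposite. If the slope is non-critical, weak admissibility applied to each $\cF_r$ shows that $w=1$.

The space $D$ is symplectic and the Hodge flag is self-dual. Since $\tpi$ is spin, \eqref{eq:tau} shows that $\cF_\bullet$ is self-dual too. So $w$ lies in the Weyl group of $\mathrm{GSp}_{2n}$, and we write $\ell(w)$ for its length in that group. In a symplectic basis adapted to both flags, their common stabiliser in $\mathfrak{gsp}(D)$ is $\mathfrak t\oplus\mathfrak u$. Here $\mathfrak t$ is the diagonal subalgebra, of dimension $n+1$, and $\mathfrak u$ is a sum of $\ell(w)$ root spaces. We identify $\mathfrak t$ with the tangent space of $\sW_0$ at $\lambda$.

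Let $r$ be the restriction of $\rho_\pi$ to a decomposition group at $p$, and put $\delta_i=z^{k_i}\mathrm{unr}(\varphi_i)$. The \emph{trianguline variety} is the Zariski closure, in the product of a framed deformation space and a space of characters, of the trianguline representations paired with their regular parameters. We need the following consequence of its local model. It applies because the $k_i$ are distinct and $\varphi_i/\varphi_j\notin\{1,p\}$ for $i\ne j$.

\begin{theorem}[{\cite[\S3.7]{BHS19}}]\label{thm:BHS}
Let $(r_\varepsilon,\delta_\varepsilon)$ be an $L[\varepsilon]$-valued point of the trianguline variety lifting $(r,\delta)$. Let $k_i+\varepsilon\dot k_i$ be the weight of $\delta_{\varepsilon,i}$.
\begin{enumerate}[(i)]
\item The parameter $\delta_\varepsilon$ is determined by $r_\varepsilon$.
\item Fontaine's nilpotent operator on $D_{\mathrm{pdR}}(r_\varepsilon)$, which vanishes exactly when $r_\varepsilon$ is de Rham, has the form $\varepsilon Y$ with $Y\in\mathrm{End}(D)$. The endomorphism $Y$ preserves both flags. It acts by $\dot k_i$ on $\cF_i/\cF_{i-1}$, and also on the graded piece of the Hodge flag of weight $k_i$.
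\end{enumerate}
\end{theorem}

\subsection{The tangent space}

\begin{lemma}\label{lem:selmer}
The Bloch--Kato Selmer group $H^1_f(\Q,\mathfrak{sp}(\rho_\pi))$ vanishes.
\end{lemma}

\begin{proof}
Let $F$ be an imaginary quadratic field ramified at a prime $\ell\notin S$. If $\rho_\pi$ became reducible over the abelian extension $F(\zeta_{p^\infty})$, it would be isomorphic to its twist by a non-trivial finite order character of $\mathrm{Gal}(F(\zeta_{p^\infty})/\Q)$. Such a character is ramified at $\ell$ or at $p$. This is impossible, as $\rho_\pi$ is unramified at $\ell$ and crystalline at $p$.

So the base change of $\pi$ to $F$ is a polarizable RACAR whose Galois representation is irreducible over $F(\zeta_{p^\infty})$. For such a representation, Thorne \cite[Thm.~A]{Tho22} proves that $H^1_f(\Q,\mathrm{ad})=0$, where $\mathrm{ad}$ is the extension to $\Q$ of the adjoint representation defined by the polarisation. This extension contains $\mathfrak{sp}(\rho_\pi)$ as a direct summand.
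\end{proof}

\begin{proposition}\label{prop:tangent}
There is an injective linear map $T_x\sC\hookrightarrow\mathfrak t^w\oplus\mathfrak u$ whose first component is the derivative of the weight map.
\end{proposition}

\begin{proof}
Shalika points are Zariski-dense in the reduced affinoid $\sC$, so their Galois representations interpolate to a pseudocharacter on $\sC$ \cite[Prop.~7.1.1]{Che04}. By (H3), after shrinking $\Omega$ it is the trace of a representation $\rho_{\sC}$ over $\cO_{\sC}$ with constant reduction (cf.\ \cite[Lem.~4.3.7]{BC09}).

Let $\delta_{\sC,i}:\Q_p^\times\to\cO_{\sC}^\times$ be the character that is $z^{\kappa_i+n+1-i}$ on $\Z_p^\times$ and sends $p$ to $u_i=U_{p,i}^\circ/U_{p,i-1}^\circ$, where $U_{p,0}^\circ=1$. By Theorem \ref{thm:A}(ii) and Lemma \ref{lem:nearby}(iii), Shalika points of non-critical slope are Zariski-dense in $\sC$. At each of them the flags are opposite, so $\delta_{\sC}$ specialises to the parameter of a triangulation \cite[\S2.4]{BC09}. Hence $(\rho_{\sC},\delta_{\sC})$ defines a morphism from $\sC$ to the trianguline variety.

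A tangent vector at $x$ gives a deformation $\rho_\varepsilon$ of $\rho_\pi$, and hence an endomorphism $Y$ as in Theorem \ref{thm:BHS}, depending linearly on the vector. By density, $\rho_\varepsilon$ has the same trace as $\rho_\varepsilon^\vee\otimes m_\varepsilon$, where $m_\varepsilon$ is the deformation of the multiplier determined by the purity weight. Since $\rho_\pi$ is irreducible, the two are isomorphic. The resulting form is alternating, because it is so modulo $\varepsilon$. Thus $Y\in\mathfrak{gsp}(D)$, and so $Y\in\mathfrak t\oplus\mathfrak u$. The $i$-th diagonal entry of $Y$ is $\dot k_i$ when computed from $\cF_\bullet$, and is $\dot k_{w(i)}$ when computed from the Hodge flag. So $\dot k\in\mathfrak t^w$.

Suppose that $Y=0$. Then the weight and the multiplier are constant, and $\rho_\varepsilon$ defines a class in $H^1(\Gamma_S,\mathfrak{sp}(\rho_\pi))$ that is de Rham at $p$. Since $\varphi_i/\varphi_j\ne p$, it is crystalline at $p$. At $\ell\ne p$, purity gives $H^0(\Q_\ell,\mathfrak{sp}(\rho_\pi)(1))=0$, so every local class is unramified. By Lemma \ref{lem:selmer}, $\rho_\varepsilon$ is the trivial deformation. By Theorem \ref{thm:BHS}(i), so is $\delta_\varepsilon$. The ring $\cO_{\sC}$ is generated over $\cO_\Omega$ by the $u_i$ and the coefficients of characteristic polynomials of Frobenius, so the tangent vector is zero.
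\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A} and Proposition \ref{prop:tangent},
\[
n+1\le\dim T_x\sC\le\dim\mathfrak t^w+\ell(w).
\]
If $w$ is a product of distinct simple reflections, then $\mathfrak t^w$ has codimension $\ell(w)$ in $\mathfrak t$. So equality holds throughout, and $\sC$ is smooth at $x$. This proves (ii).

If $w=1$, then moreover $\mathfrak u=0$, so the derivative of the weight map is an isomorphism and $\sC$ is \'etale at $x$. If $w\ne1$, the derivative has image in $\mathfrak t^w\ne\mathfrak t$, so $\sC$ is not \'etale at $x$. Finally, if $\sE$ were \'etale at $x$, it would be smooth of dimension $n+1$ there, and so would coincide with $\sC$ near $x$. This proves (i).
\end{proof}

\section{$p$-adic $L$-functions in families of arbitrary slope}\label{sec:L}

Let $\tpi$ be spin and let $K^p=G(\widehat\Z^p)$. Let $J\subset\cO_{\sU}$ be the ideal of $\sC$.

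\begin{lemma}\label{lem:factor}
The map $\Ev^\Omega$ kills $JM$. For $\Phi\in M^\pm$, the function $\Ev^\Omega(\Phi)$ is supported on the characters $\xi$ with $\xi(-1)=\pm1$.
\end{lemma}

\begin{proof}
For each $j\in\Z$, the dominant $\lambda'\in\Omega$ with $j\in\Crit(\lambda')$ are Zariski-dense in $\Omega$. So the points $(\lambda',\chi z^j)$ of Proposition \ref{prop:ev}(i) are Zariski-dense in $\Omega\times\sX$, and it suffices to check both assertions at these points.

Let $\Phi\in M$. By Lemma \ref{lem:nearby}(i), the generalised eigenspaces in which $\cl_{\lambda'}\Phi$ has components are cuspidal and regular at $p$, so $\cH$ acts on each of them by scalars. For $T\in J$, the class $\cl_{\lambda'}(T\Phi)$ therefore has no component at a Shalika point, and $\cE^j_\chi$ kills it by Proposition \ref{prop:ev}(ii). All Shalika points of $\sU$ are spin, by Lemma \ref{lem:nearby}(ii), so the second assertion follows from Proposition \ref{prop:ev}(ii) and (iv).
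\end{proof}

\begin{lemma}\label{lem:generic}
There are classes $\Phi^\pm\in M^\pm$ with $\cl_\lambda\Phi^\pm=\phi_{\tpi}^\pm$ that generate $M^\pm/JM^\pm$ over a dense Zariski-open subset of $\sC$.
\end{lemma}

\begin{proof}
Outside a proper Zariski-closed subset $Z\subset\Omega$, all the modules $H^i_c(S_K,\sD_\Omega)^{\le h}$ are locally free, so their formation commutes with specialisation. Let $y$ be a Shalika point of non-critical slope, of weight $\lambda_y\notin Z$. Then the fibre of $M^\pm$ at $y$ is the line $H^t_c(S_K,\sD_{\lambda_y})^\pm_{\tpi_y}$. Such points are Zariski-dense in $\sC$, so $M^\pm/JM^\pm$ has generic rank one on each component.

By Theorem \ref{thm:lift}, the lifts of $\phi_{\tpi}^\pm$ form a non-empty affine space over $L$. It is stable under translation by $\mathfrak m_\lambda M^\pm$, where $\mathfrak m_\lambda\subset\cO_\Omega$ is the maximal ideal of $\lambda$. So the lifts that vanish at the generic point of a given component form a proper affine subspace. We choose $\Phi^\pm$ outside these finitely many subspaces.
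\end{proof}

Put $\Phi_{\sC}=\Phi^++\Phi^-$. By Lemma \ref{lem:factor}, the formula
\[
\langle\cL_p^{\sC},a\rangle=\Ev^\Omega(a\,\Phi_{\sC}),\qquad a\in\cO_{\sC}=\cO_{\sU}/J,
\]
defines a section $\cL_p^{\sC}$ of $\omega_{\sC}$ over $\sC\times\sX$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i) Let $y$ be a Shalika point of non-critical slope. We saw in \S\ref{sec:ram} that such points are Zariski-dense. By Lemma \ref{lem:nearby}, $\tpi_y$ satisfies the hypotheses of \cite[Thm.~A]{BDGJW}, so $\sU$ is \'etale at $y$. By Theorem \ref{thm:A}(ii), it coincides with $\sC$ near $y$.

Choose $a\in\cO_{\sU}$ lifting the idempotent of $y$ in the fibre over $\lambda_y$. Then $\cL_p^{\sC}(y,-)=\langle\cL_p^{\sC},a\rangle(\lambda_y,-)$. The specialisation of $a\Phi^\pm$ at $\lambda_y$ lies in the line $H^t_c(S_K,\sD_{\lambda_y})^\pm_{\tpi_y}$, so it equals $c_y^\pm\Phi^\pm_{\tpi_y}$ for a constant $c_y^\pm$. The formula now follows from the compatibility of $\Ev^\Omega$ with specialisation and from Lemma \ref{lem:factor}. We have $c_y^\pm\ne0$ whenever $\lambda_y\notin Z$ and $y$ lies in the open set of Lemma \ref{lem:generic}.

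(ii) We have $\cl_\lambda(a\Phi_{\sC})=a(x)(\phi_{\tpi}^++\phi_{\tpi}^-)$. Now apply Proposition \ref{prop:ev}(i) and (iv).

(iii) Shrink $\Omega$ so that $\sC$ is smooth. Then $\sC\to\Omega$ is finite, flat and Gorenstein, so after shrinking again $\omega_{\sC}$ has a basis $\vartheta$. We identify $\cL_p^{\sC}$ with the function for which $\langle\cL_p^{\sC},a\rangle=\vartheta(a\cL_p^{\sC})$.

Let $A=\cO_{\sC}/\mathfrak m_\lambda\cO_{\sC}$, a local Artinian $L$-algebra. The pairing $(a,a')\mapsto\vartheta(aa')$ on $A$ is perfect, so there is a unique $\mathfrak s\in A$ with $\vartheta(a\mathfrak s)=a(x)$ for all $a$. It spans the annihilator of the maximal ideal, that is, the socle. By (ii), the image of $\cL_p^{\sC}(-,\chi z^j)$ in $A$ is $\cI(\tpi,\chi,j)\,\mathfrak s$.

If $w_{\tpi}\ne1$, then $A\ne L$ by Theorem \ref{thm:B}, so $\mathfrak s(x)=0$. If $w_{\tpi}=1$, then $\sC\cong\Omega$, and taking $\vartheta$ to be the identity gives $\mathfrak s=1$. In that case, for each sign choose $\xi=\chi z^{-\lambda_{n+1}}$ of that sign. As in Proposition \ref{prop:spin}, the corresponding $L$-value is non-zero, so $\cL_p^{\sC}(x,\xi)\ne0$. After shrinking $\Omega$, the function $\cL_p^{\sC}(-,\xi)$ has no zeros, and hence every $c_y^\pm$ is non-zero.
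\end{proof}

\end{document}
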